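\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\mm}{\boldsymbol{m}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\ee}{\boldsymbol{e}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\MM}{\boldsymbol{M}}
\newcommand{\UU}{\boldsymbol{U}}
\newcommand{\EE}{\boldsymbol{E}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\pphi}{\boldsymbol{\varphi}}
\newcommand{\ppsi}{\boldsymbol{\psi}}
\newcommand{\res}{\mathcal{R}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Sloc}{\mathcal{S}_{\rm loc}}
\newcommand{\Cloc}{C_{\rm loc}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\II}{\mathcal{I}_h}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\renewcommand{\Re}{\operatorname{Re}}
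\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{algorithm}[lemma]{Algorithm}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title[Impossibility of error control in micromagnetics]{Impossibility of error control for weak solutions\\in computational micromagnetics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Landau--Lifshitz--Gilbert equation (LLG) in three dimensions with initial states of finite energy. Several integrators converge to weak solutions of LLG along subsequences, but all known rates and a~posteriori bounds require a regular solution. We prove that, for every numerical method, some such assumption is necessary. We construct a computable initial state of arbitrarily small energy for which no algorithm can return, for a prescribed tolerance, a function that is this close in $L^2$ to some locally dissipative weak solution. All limits of the midpoint scheme are locally dissipative. Hence, none of them is computable, and the scheme approaches its set of limits more slowly than any computable rate. No applied field is used. The proof rests on a smooth self-similar solution of LLG, which we show to be linearly unstable for every value of the damping.
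\end{abstract}

\maketitle

\section{Introduction}

The Landau--Lifshitz--Gilbert equation (LLG) governs the magnetization of a ferromagnet; see~\eqref{eq:llg} below. Every initial state of finite energy gives rise to a global weak solution~\cite{Vis85,AS92}. Weak solutions need not be unique~\cite{AS92}, but those with an energy inequality agree with a strong solution as long as the latter exists~\cite{DS14,DIP20}. Accordingly, the numerical analysis of LLG has two branches. The first one assumes only finite energy and proves that a subsequence of the discrete solutions converges to some weak solution. This goes back to~\cite{BP06} for the midpoint scheme and to~\cite{Alo08} for the tangent plane scheme. The work~\cite{PRS18} extends it to an implicit-explicit midpoint scheme with general lower-order terms. The second branch assumes a regular solution and proves a~priori rates~\cite{FT17,AFKL21,Soe26} or a~posteriori bounds~\cite{Kar26}, which in turn drive adaptive algorithms~\cite{DK26}.

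Results of the first branch apply to all data, but they do not tell how accurate a given computation is. It is natural to ask whether a sharper analysis, an error estimator, or a better scheme can supply this information. Nonuniqueness does not settle the question. A method might select one solution, or it might approach the \emph{set} of all solutions at a known speed.

The present work gives a negative answer, which covers all methods at once. Already for the exchange field alone, there is a computable initial state for which no algorithm can approximate the set of locally dissipative weak solutions up to a prescribed tolerance (Theorem~\ref{thm:main}). Local dissipativity is a local energy inequality, and we show that every limit of the midpoint scheme satisfies it. Thus, the convergence theorems of~\cite{BP06,PRS18} cannot be supplemented by any computable rate or by any reliable estimator which tends to zero (Corollary~\ref{cor:main}). For the larger class of weak solutions with only the global energy inequality, we prove that no choice of solution depends continuously on the data. This rules out algorithms with error control that work for all data.

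For ordinary differential equations with a continuous right-hand side, examples without computable solutions are due to~\cite{Abe71,PR79}. We follow their idea of placing one unstable building block for each program. There, however, the instability is put into the equation, whereas here the equation is fixed and only the initial state can be chosen. The example of~\cite{PR81} for the wave equation is of a different kind, since it disappears in the energy norm~\cite{WZ02}. We are not aware of earlier results of this type for LLG.

Our building block is an unstable self-similar solution. That such an instability leads to nonuniqueness is the scenario of~\cite{JS15}, which was realized for the forced Navier--Stokes equations in~\cite{ABC22}. Self-similar solutions with common initial data are known for the corotational harmonic map heat flow~\cite{GR11,GGM17} and, with infinite energy, for LLG in one dimension~\cite{GdL19}. For LLG, there is no comparison principle and the linearization is not self-adjoint. We obtain an unstable eigenvalue from a normal family argument for Fredholm determinants, combined with a trace limit in the spirit of~\cite{KMS53}. The passage to the nonlinear equation uses approximate solutions of high order as in~\cite{Gre00} and a localized form of the relative energy estimates of~\cite{DS14,DIP20}.

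\section{Model problem and discretization}

This section recalls the notion of a weak solution and the midpoint scheme, shows that the limits of the scheme are locally dissipative, and fixes the meaning of computability. Throughout, $\ee_1,\ee_2,\ee_3$ is the standard basis of $\R^3$, and $B_r$ is the open ball of radius $r$ about the origin.

\subsection{Model problem}
Let $\Omega\subset\R^3$ be a bounded polyhedral Lipschitz domain, $T>0$, and $\alpha>0$. We keep only the exchange field and scale the exchange constant to one. Given $\mm^0\in H^1(\Omega;\Sp)$, LLG reads
\begin{equation}\label{eq:llg}
\begin{gathered}
\partial_t\mm=-\mm\times\Delta\mm+\alpha\,\mm\times\partial_t\mm\quad\text{in }\Omega_T:=(0,T)\times\Omega,\\
\partial_{\mathbf n}\mm=0\quad\text{on }(0,T)\times\partial\Omega,\qquad \mm(0)=\mm^0 .
\end{gathered}
\end{equation}
A smooth map $\uu$ with values in $\Sp$ solves the differential equation if and only if its residual
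\begin{equation}\label{eq:res}
\res[\uu]:=\alpha\,\partial_t\uu+\uu\times\partial_t\uu-\Delta\uu-|\nabla\uu|^2\uu
\end{equation}
vanishes. Note that $\res[\uu]\cdot\uu=0$.

\begin{definition}\label{def:weak}
A function $\mm$ is a \emph{physical weak solution} if {\rm(i)--(iii)} hold:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\mm\in H^1(\Omega_T;\Sp)$ and $\mm(0)=\mm^0$ in the sense of traces;
\item for all $\pphi\in H^1(\Omega_T;\R^3)$, it holds that
\[
\int_{\Omega_T}\partial_t\mm\cdot\pphi=\int_{\Omega_T}(\mm\times\nabla\mm):\nabla\pphi+\alpha\int_{\Omega_T}(\mm\times\partial_t\mm)\cdot\pphi;
\]
\item $\frac12\norm{\nabla\mm(\tau)}{L^2(\Omega)}^2+\alpha\norm{\partial_t\mm}{L^2(\Omega_\tau)}^2\le\frac12\norm{\nabla\mm^0}{L^2(\Omega)}^2$ for almost all $\tau\in(0,T)$.
\end{enumerate}
It is \emph{locally dissipative} with constant $\Cloc\ge0$ if, in addition, {\rm(iv)} holds:
\begin{enumerate}[label={\rm(\roman*)},start=4]
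\item there is a bounded, weakly-$*$ measurable family of nonnegative measures $\mathfrak d_t$ on $\overline\Omega$ such that, for every $\zeta\in C^\infty(\R^3)$, $\chi:=\zeta^2$, and almost all $\tau\in(0,T)$,
\begin{equation}\label{eq:local}
\begin{split}
&\frac12\int_\Omega\chi|\nabla\mm(\tau)|^2+\int_{\overline\Omega}\chi\dd\mathfrak d_\tau+\alpha\int_{\Omega_\tau}\chi|\partial_t\mm|^2+\int_{\Omega_\tau}\partial_t\mm\cdot(\nabla\chi\cdot\nabla)\mm\\
&\qquad\le\frac12\int_\Omega\chi|\nabla\mm^0|^2+\Cloc\int_0^\tau\!\!\int_{\overline\Omega}|\nabla\zeta|^2\dd\mathfrak d_t\dd t .
\end{split}
\end{equation}
\end{enumerate}
We denote the two solution sets by $\Sol(\mm^0)$ and $\Sloc(\mm^0)$.
\end{definition}

Properties (i)--(iii) are those of~\cite{AS92,PRS18}. For $\mathfrak d=0$, estimate~\eqref{eq:local} is the usual local energy inequality. The measure $\mathfrak d$ makes room for energy which is lost in a weak limit. Choosing $\pphi=\mm\times\ppsi$ in (ii), we see that every smooth $\ppsi$ satisfies
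\begin{equation}\label{eq:weak2}
\int_{\Omega_\tau}(\alpha\,\partial_t\mm+\mm\times\partial_t\mm)\cdot\ppsi+\int_{\Omega_\tau}\nabla\mm:\nabla\ppsi=\int_{\Omega_\tau}|\nabla\mm|^2\,\mm\cdot\ppsi .
\end{equation}
Definition~\ref{def:weak}, including the value of $\Cloc$, is invariant under the scaling $\mm\mapsto\mm(\rho^2t,x_0+\rho x)$, which divides the energy by $\rho$.

\subsection{Midpoint scheme}
Let $\mathcal T_h$ be a quasi-uniform family of tetrahedral meshes of $\Omega$, and let $\boldsymbol V_h$ be the space of continuous piecewise affine vector fields. With the nodal interpolant $\II$, define $\langle\pphi,\ppsi\rangle_h:=\int_\Omega\II(\pphi\cdot\ppsi)$. Define $\Delta_h:\boldsymbol V_h\to\boldsymbol V_h$ by $\langle\Delta_h\pphi_h,\ppsi_h\rangle_h=-\int_\Omega\nabla\pphi_h:\nabla\ppsi_h$. Let $k$ be the time-step size and $t_i:=ik$.

\begin{algorithm}[\cite{BP06}]\label{alg:mp}
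Input: $\mm_h^0\in\boldsymbol V_h$.\\
Loop: For $0\le i<T/k$, find $\mm_h^{i+1}\in\boldsymbol V_h$ such that $\vv_h^i:=(\mm_h^{i+1}-\mm_h^i)/k$ and $\overline\mm_h^i:=(\mm_h^{i+1}+\mm_h^i)/2$ satisfy, at every node,
\begin{equation}\label{eq:mp}
\vv_h^i=-\overline\mm_h^i\times(\Delta_h\overline\mm_h^i-\alpha\vv_h^i).
\end{equation}
Output: The function $\mm_{hk}$ which is piecewise affine in time with $\mm_{hk}(t_i)=\mm_h^i$.
\end{algorithm}

In our setting, this is also the scheme of~\cite{PRS18}. On $[t_i,t_{i+1})$, let $\mm_{hk}^-:=\mm_h^i$, $\mm_{hk}^+:=\mm_h^{i+1}$, $\overline\mm_{hk}:=\overline\mm_h^i$, and $\vv_{hk}:=\vv_h^i$. Suppose that
\begin{equation}\label{eq:init}
\mm_h^0\to\mm^0\text{ in }H^1(\Omega)\quad\text{and}\quad\sup\nolimits_h\norm{\mm_h^0}{L^\infty(\Omega)}<\infty .
\end{equation}
We use the following result from~\cite{BP06} and~\cite[Section~3]{PRS18}. The system~\eqref{eq:mp} is solvable. Every sequence $(h,k)\to(0,0)$ has a subsequence along which $\mm_{hk}$ converges weakly in $H^1(\Omega_T)$ to some $\mm\in\Sol(\mm^0)$. Moreover, $\mm_{hk}$, $\mm_{hk}^\pm$, and $\overline\mm_{hk}$ are bounded in $L^\infty(0,T;H^1(\Omega))$ and converge to $\mm$ in $L^2(\Omega_T)$.

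\begin{proposition}\label{prop:mp}
Every such limit is locally dissipative, where $\Cloc$ depends only on $\alpha$ and the shape regularity of the meshes. In particular, for this constant, $\Sloc(\mm^0)\neq\emptyset$ and $\dist_{L^2(\Omega_T)}(\mm_{hk},\Sloc(\mm^0))\to0$ as $(h,k)\to(0,0)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\overline\chi$ be the elementwise mean of $\chi=\zeta^2$. For $\vv\in\boldsymbol V_h$, define $F_h(\vv):=\nabla\II(\chi\vv)-\overline\chi\,\nabla\vv$. By~\eqref{eq:mp}, it holds that $\alpha|\vv_h^i|^2=\vv_h^i\cdot\Delta_h\overline\mm_h^i$ at every node. We multiply by $\chi$ and sum over nodes and time-steps. For $\tau\in[t_i,t_{i+1})$, this gives
\begin{equation}\label{eq:disclocal}
\frac12\int_\Omega\overline\chi|\nabla\mm_{hk}^+(\tau)|^2+\int_0^{t_{i+1}}\Big(\alpha\langle\chi\vv_{hk},\vv_{hk}\rangle_h+\int_\Omega\nabla\overline\mm_{hk}:F_h(\vv_{hk})\Big)\dd t=\frac12\int_\Omega\overline\chi|\nabla\mm_h^0|^2 .
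\end{equation}
Convexity yields $\langle\chi\vv,\vv\rangle_h\ge\int_\Omega\chi|\vv|^2-Ch\norm{\vv}{L^2(\Omega)}^2$. On $K\in\mathcal T_h$, we have $F_h(\vv)=\nabla\II((\chi-\overline\chi|_K)\vv)$ and hence
\begin{equation}\label{eq:Fh}
\norm{F_h(\vv)}{L^2(K)}\le C\norm{\nabla\chi}{L^\infty(K)}\norm{\vv}{L^2(K)} .
\end{equation}
For a smooth, compactly supported matrix field $\Psi$, integration by parts shows that
\[
\int_\Omega\big(F_h(\vv)-\vv\otimes\nabla\chi\big):\Psi=\int_\Omega\big(\chi\vv-\II(\chi\vv)\big)\cdot\operatorname{div}\Psi+\int_\Omega(\chi-\overline\chi)\nabla\vv:\Psi .
\]
Since $\nabla\vv$ is elementwise constant, both terms are $O(h\norm{\vv}{L^2(\Omega)})$. Therefore, $F_h(\vv_{hk})\rightharpoonup\partial_t\mm\otimes\nabla\chi$ in $L^2(\Omega_T)$. For smooth $\ww$, we even have $F_h(\II\ww)\to\ww\otimes\nabla\chi$ uniformly.

{\bf Step 2.} Along a further subsequence, $\frac12|\nabla(\mm_{hk}^+-\mm)|^2$ converges weakly-$*$ to a family of measures $\mathfrak d_t$. A shift in time shows that $\mm_{hk}^-$ yields the same limit. By convexity, every limit of $\frac12|\nabla(\overline\mm_{hk}-\mm)|^2$ is at most $\mathfrak d$. For smooth $\ww$ on $\overline{\Omega_T}$, we split
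\[
\nabla\overline\mm_{hk}:F_h(\vv_{hk})=\nabla\mm:F_h(\vv_{hk})+\nabla(\overline\mm_{hk}-\mm):F_h(\II\ww)+\nabla(\overline\mm_{hk}-\mm):F_h(\vv_{hk}-\II\ww).
\]
After integration, the first term tends to the flux term in~\eqref{eq:local}, and the second term tends to zero. By~\eqref{eq:Fh} and $|\nabla\chi|=2|\zeta||\nabla\zeta|$, the integral of the third term is at least
\[
-\alpha\int\chi|\vv_{hk}-\II\ww|^2-\frac{\Cloc}2\int|\nabla\zeta|^2|\nabla(\overline\mm_{hk}-\mm)|^2-O(h).
\]
Moreover, $\int\chi(|\vv_{hk}|^2-|\vv_{hk}-\II\ww|^2)\to\int\chi(|\partial_t\mm|^2-|\partial_t\mm-\ww|^2)$. We integrate~\eqref{eq:disclocal} against a nonnegative test function in $\tau$ and pass to the limit. Finally, we let $\ww\to\partial_t\mm$ in $L^2(\Omega_T)$. This proves~\eqref{eq:local}.
\end{proof}

\subsection{Computable functions}
We use the standard notions of computable analysis~\cite{PR89}. A \emph{program} is a Turing machine. A real number is \emph{computable} if a program returns, for each rational $\varepsilon>0$, a rational number within distance $\varepsilon$. An element of $L^2$ or $W^{1,q}$ on a bounded set is computable if a program does the same with vector-valued polynomials with rational coefficients. A sequence is computable if one program does this for all of its members. The use of polynomials is only a convention, since finite element functions with rational data can be converted into them up to any tolerance. Maxima and integrals of explicitly given smooth functions over balls and cylinders are computable. A strict inequality between computable numbers, if true, can be verified in finitely many steps.

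\section{Main theorem}

\subsection{Statement and discussion of the main theorem}

\begin{theorem}\label{thm:main}
Let $\alpha>0$, and let $q\in[2,3)$ be rational.

{\rm(a)} There exist $\bg\in W^{1,q}(\Omega;\Sp)$ and maps $\bg_j^\pm\in C^\infty(\overline\Omega;\Sp)$, constant near $\partial\Omega$, such that $\bg_j^+\to\bg$ and $\bg_j^-\to\bg$ in $W^{1,q}(\Omega)$, while
\[
\liminf_{j\to\infty}\ \dist_{L^2(\Omega_T)}\big(\Sol(\bg_j^+),\Sol(\bg_j^-)\big)>0\qquad\text{for every }T>0 .
\]

{\rm(b)} Let $\alpha$ be computable, and let $\eta>0$. There exists a computable $\mm^0\in W^{1,q}(\Omega;\Sp)$ with $\norm{\mm^0-\ee_3}{W^{1,q}(\Omega)}<\eta$, which is smooth outside a countable compact subset of $\Omega$ and has the following property. For all $T>0$ and $\Cloc\ge0$, no program returns, for every rational $\varepsilon>0$, a function $\ww_\varepsilon$ with
\begin{equation}\label{eq:task}
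\dist_{L^2(\Omega_T)}\big(\ww_\varepsilon,\Sloc(\mm^0)\big)\le\varepsilon .
\end{equation}
In particular, no locally dissipative weak solution with initial state $\mm^0$ is computable.
\end{theorem}

The program in (b) may be designed for this one initial state, its running time is unrestricted, and the solution which it approximates may change with $\varepsilon$.

\begin{corollary}\label{cor:main}
Let $\mm^0$ be as in Theorem~\ref{thm:main}~{\rm(b)}, and let $(\ww_j)$ be any computable sequence in $L^2(\Omega_T)$. If a computable sequence $(\eta_j)$ satisfies
\[
\dist_{L^2(\Omega_T)}\big(\ww_j,\Sloc(\mm^0)\big)\le\eta_j\qquad\text{for all }j,
\]
then $\inf_j\eta_j>0$. In particular, for every computable null sequence $(\eta_j)$, this estimate fails for infinitely many $j$.
\end{corollary}

\begin{proof}
If $\inf_j\eta_j=0$, a program can search for $j$ with $\eta_j<\varepsilon/2$ and return an $\varepsilon/2$-approximation of $\ww_j$. This contradicts the theorem. The last claim follows by discarding finitely many indices.
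\end{proof}

\begin{remark}
The numbers $\eta_j$ may be an a~priori rate or the values of an a~posteriori estimator, and $\ww_j$ may come from any uniform or adaptive method. For rational meshes and data, \eqref{eq:mp} is a polynomial system with rational coefficients, so that a solution can be computed. Initial values with~\eqref{eq:init} are obtained by rounding a quasi-interpolant of $\mm^0$. By Proposition~\ref{prop:mp}, the distance of the midpoint approximations to $\Sloc(\mm^0)$ then tends to zero. By Corollary~\ref{cor:main}, it obeys no computable rate, not even one like $1/\log\log(1/h+1/k)$. A further selection criterion does not help, since it only makes the solution set smaller.
\end{remark}

\begin{remark}
By part~{\rm(a)}, no choice of a physical weak solution is continuous at $\bg$ as a map from $H^1(\Omega)$ to $L^2(\Omega_T)$. An algorithm which reads its data through finitely many $H^1$-approximations cannot distinguish $\bg$ from $\bg_j^\pm$ for large $j$. Hence, there is a fixed tolerance which no such algorithm attains for all data. Moreover, for any sequence $(h,k)\to(0,0)$, we may choose $\mm_h^0=\II\bg_j^\pm$ with alternating signs and $j\to\infty$ slowly. Then, \eqref{eq:init} holds with $\mm^0=\bg$, but $\mm_{hk}$ has at least two accumulation points.
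\end{remark}

\begin{remark}
Part~{\rm(b)} uses~\eqref{eq:local} to decouple infinitely many singular points of $\mm^0$. We do not know whether it remains true with $\Sol$ in place of $\Sloc$, or with a smooth initial state.
\end{remark}

The proof of Theorem~\ref{thm:main} consists of four steps:
\begin{itemize}
\item Construct a family of smooth self-similar solutions (Section~\ref{sec:profile}).
\item Show that one of them is linearly unstable (Section~\ref{sec:spectrum}).
\item Deduce two approximate solutions with the same initial state, each of which traps the weak solutions starting on it (Sections~\ref{sec:branches}--\ref{sec:stability}).
\item Use one copy of this pair against each program (Section~\ref{sec:proofb}).
\end{itemize}

\section{An unstable self-similar solution}

\subsection{Rotating self-similar solutions}\label{sec:profile}
Let $R(\theta)$ be the rotation about $\ee_3$ by the angle $\theta$, and let $\gamma\ge1$. Write
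\begin{equation}\label{eq:ansatz}
\uu(t,x)=R(\gamma s)\,\mmu(s,y)\quad\text{with}\quad s=\log t,\quad y=x/\sqrt t .
\end{equation}
Then, $t\,\res[\uu]=R(\gamma s)\,\res_\gamma[\mmu]$, where
\[
\res_\gamma[\mmu]:=(\alpha+\mmu\times)\big(\partial_s\mmu+\gamma\,\ee_3\times\mmu-\tfrac12(y\cdot\nabla)\mmu\big)-\Delta\mmu-|\nabla\mmu|^2\mmu .
\]
We look for a stationary solution $\MM=\MM(r)$, $r=|y|$, with $\MM(0)=\ee_1$ and $\MM'(0)=0$, i.e.,
\begin{equation}\label{eq:ode}
\MM''+\tfrac2r\MM'+|\MM'|^2\MM=(\alpha+\MM\times)\big(\gamma\,\ee_3\times\MM-\tfrac r2\MM'\big).
\end{equation}
Writing $\MM''+\frac2r\MM'=r^{-2}(r^2\MM')'$, we obtain a Volterra equation, which Picard iteration solves near $r=0$. The function $|\MM|^2-1$ solves a homogeneous linear equation with zero data and hence vanishes. By elliptic regularity, $\MM(|y|)$ is smooth.

Let $\EE_1$ and $\EE_2=\MM\times\EE_1$ be the parallel frame along $\MM$, given by $\EE_i'=-(\EE_i\cdot\MM')\MM$ and $\EE_1(0)=\ee_2$. It identifies tangent vectors with elements of $\R^2$. Covariant derivatives become ordinary derivatives, and $\MM\times$ becomes the rotation $J$ by $\pi/2$. Let $p$ and $\xi$ represent $\MM'$ and $\ee_3\times\MM$, and put $W:=\gamma\xi-\frac r2p$. Then,
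\begin{equation}\label{eq:frame}
p'+\tfrac2rp=(\alpha+J)W,\qquad \xi'=M_3Jp,\qquad M_3'=p\cdot J\xi,\qquad |\xi|^2=1-M_3^2 .
\end{equation}

\begin{lemma}\label{lem:profile}
The solution $\MM$ exists on $[0,\infty)$ and has the following properties.

{\rm(a)} With $C$ independent of $\gamma$, it holds that $|p|\le C\gamma r/(1+r^2)$ and $|p'|\le C\gamma$.

{\rm(b)} For fixed $\gamma$, $j\ge0$, and $r\ge1$, it holds that $|\MM^{(j)}|+|\EE_i^{(j)}|\lesssim r^{-j}$ and $|W^{(j)}|\lesssim r^{-2-j}$. Moreover, there is $\MM_\infty\in\Sp$ with $|R(-2\gamma\log r)\MM(r)-\MM_\infty|\lesssim r^{-2}$.

{\rm(c)} There is $c>0$ such that $\max_{[0,1]}|p|\ge c\gamma$ for all sufficiently large $\gamma$.
\end{lemma}

\begin{proof}
{\bf Step 1 (Proof of (a)).} Let $w:=r^2e^{\alpha r^2/4}$. Since $J$ is skew-symmetric, \eqref{eq:frame} yields $(w|p|)'\le\gamma\sqrt{1+\alpha^2}\,w$. Together with $\int_0^rw\lesssim w(r)\,r/(1+r^2)$, this proves the bound for $p$ and global existence. The bound for $p'$ follows from~\eqref{eq:frame}.

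{\bf Step 2 (Proof of (b)).} From~\eqref{eq:frame}, we obtain
\begin{equation}\label{eq:W}
W'+\tfrac r2(\alpha+J)W=(\gamma M_3J+\tfrac12)\,p .
\end{equation}
We prove $|p^{(j)}|\lesssim r^{-1-j}$ by induction, where (a) is the case $j=0$. If this holds up to order $j$, then $\MM'=p_1\EE_1+p_2\EE_2$ and $\EE_i'=-p_i\MM$ give the bounds for $\MM$ and $\EE_i$ up to order $j+1$. Differentiating~\eqref{eq:W} $j$ times and using the bound for $W^{(j-1)}$, we get $|W^{(j)}|'\le-\frac{\alpha r}2|W^{(j)}|+Cr^{-1-j}$. Hence, $|W^{(j)}|\lesssim r^{-2-j}$, and~\eqref{eq:frame} gives the bound for $p^{(j+1)}$. Finally, the derivative of $R(-2\gamma\log r)\MM$ has modulus $2|W|/r\lesssim r^{-3}$.

{\bf Step 3 (Proof of (c)).} By~\eqref{eq:frame}, it holds that
\[
(w\,p\cdot\xi)'=w\big(\alpha\gamma|\xi|^2+\tfrac r2M_3'\big).
\]
For $r\le1$, integration by parts bounds the integral of the last term by $Cr^3$. We pass to $z=\sqrt\gamma\,r$ and $\widehat p=p/\sqrt\gamma$, and we put $S(z):=\int_0^z\sigma^2|\xi(\sigma)|^2\dd\sigma$. With constants independent of $\gamma$, we obtain
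\begin{equation}\label{eq:flux}
z^2\,\widehat p\cdot\xi\ge c_1S(z)-C_0z^3/\gamma\qquad\text{for }0\le z\le\sqrt\gamma .
\end{equation}
Let $1\le n\le\sqrt\gamma$ be an integer, and let $Q:=|\widehat p|+|\xi|$ at $z=n$. We claim that
\begin{equation}\label{eq:obs}
\int_n^{n+1}|\xi|^2\dd z\ge c_2\min\{1,Q^2\}.
\end{equation}
On $[n,n+1]$, \eqref{eq:frame} gives $|\partial_z\widehat p|+|\partial_z\xi|\lesssim|\widehat p|+|\xi|$ and hence $|\widehat p|+|\xi|\simeq Q$. We may assume $Q>0$. Let $Q_1:=\min\{1,Q\}$, and let $I\subset[n,n+1]$ be an interval of length $\epsilon/(1+Q)$, where $\epsilon$ is a small constant. Suppose that $|\xi|\le\epsilon^2Q_1$ on $I$. Then, $|\widehat p|\gtrsim Q$ and $|M_3|\ge1/2$ on $I$, while $\widehat p$ varies by $O(\epsilon Q)$. By $\partial_z\xi=M_3J\widehat p$, the vector $\xi$ changes along $I$ by at least $c\,\epsilon Q_1$. This is a contradiction for small $\epsilon$. So, $|\xi|>\epsilon^2Q_1$ somewhere in $I$. Since $|\partial_z\xi|\lesssim Q$, we have $|\xi|\ge\epsilon^2Q_1/2$ on a fixed fraction of $I$. Summing over disjoint intervals $I$, we prove~\eqref{eq:obs}.

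Since $Q^2\ge\widehat p\cdot\xi$ at $z=n$, the estimates~\eqref{eq:flux}--\eqref{eq:obs} imply
\[
S(n+1)-S(n)\ge c_2\min\{n^2,\ c_1S(n)-C_0n^3/\gamma\}.
\]
Moreover, $|\xi(0)|=1$ and (a) give $S(1)\ge c_3>0$. Let $n_0:=\lceil14/(c_1c_2)\rceil$ and $\theta:=\min\{c_3/n_0^3,\,c_2/7\}$, and let $\gamma\ge2C_0/(c_1\theta)$. Then, $S(n)\ge\theta n^3$ for $n\le n_0$. If this holds for some $n\ge n_0$, then $S(n+1)-S(n)\ge7\theta n^2$, so that it holds for $n+1$. At $z=\lfloor\sqrt\gamma\rfloor$, estimate~\eqref{eq:flux} now yields $|\widehat p|\ge\widehat p\cdot\xi\ge c_1\theta z/2$. This proves~(c).
\end{proof}

\subsection{Linear instability}\label{sec:spectrum}
We linearize $\res_\gamma$ at $\MM$ in the direction of a radial tangent field $V$. The operator $\mmu\times$ commutes with covariant derivatives, and the tangential part of $\ee_3\times V$ is $M_3JV$. The term $\Delta\mmu+|\nabla\mmu|^2\mmu$ yields the Jacobi operator $\Delta V+AV$ with $A:=|p|^2I-p\otimes p$. Hence, the linearization is $(\alpha+J)(\partial_s-L)$, where
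\[
L:=L_0+ZA,\qquad L_0:=Z\Delta+\tfrac12y\cdot\nabla-\gamma M_3J,\qquad Z:=(\alpha+J)^{-1}.
\]
The Hermitian part of $Z$ is $\alpha_0I$ with $\alpha_0:=\alpha/(1+\alpha^2)$. Let $H$ be the space of radial functions in $H^1(\R^3;\C^2)$. Equations are understood in the sense of distributions, and eigenfunctions are required to lie in $H$.

\begin{lemma}\label{lem:resolvent}
Let $\Re\lambda>0$ and $F\in H^*$.

{\rm(a)} The equation $(\lambda-L_0)V=F$ has a unique solution $V\in H$, and
\begin{equation}\label{eq:coercive}
\Re\lambda\,\norm{V}{L^2}^2+\alpha_0\norm{\nabla V}{L^2}^2\le\Re\langle F,V\rangle .
\end{equation}

{\rm(b)} If $\lambda$ is not an eigenvalue of $L$, then $(\lambda-L)V=F$ has a solution $V\in H$. The real parts of the eigenvalues of $L$ are bounded from above.

{\rm(c)} If $V\in H$ and $(\lambda-L)V$ is a Schwartz function, then $V$ is a Schwartz function.
\end{lemma}

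\begin{proof}
The term $\gamma M_3J$ is skew-Hermitian, and $\Re\int(y\cdot\nabla V)\cdot\overline V=-\frac32\norm V{L^2}^2$ for compactly supported $V$. Thus, the Lax--Milgram lemma on balls and a weak limit give a solution in (a). To see that every solution in $H$ satisfies~\eqref{eq:coercive}, test with $\zeta(y/\varrho)^2V$ for a cut-off function $\zeta$, and let $\varrho\to\infty$. Here, $y\cdot\nabla(\zeta(y/\varrho))$ is bounded and tends to zero pointwise. This also proves uniqueness.

Since $A$ is bounded and tends to zero at infinity, it is compact from $H$ to $L^2$. The Fredholm alternative and~\eqref{eq:coercive} prove~(b).

For (c), test in the same way with $\omega^2V$, where $\omega:=\min\{\langle y\rangle,\varrho\}^j$ and $\langle y\rangle:=(1+|y|^2)^{1/2}$. Since $y\cdot\nabla\omega\ge0$, the drift term keeps its sign. The additional terms are bounded by $\frac{\alpha_0}2\norm{\omega\nabla V}{L^2}^2+C_j\int\langle y\rangle^{-2}\omega^2|V|^2$, and the last integral can be absorbed outside a ball which is independent of $\varrho$. Hence, $\langle y\rangle^jV\in H^1$ for all $j$. The coefficients of $L$ and their derivatives grow at most polynomially. Elliptic estimates on unit balls conclude the proof.
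\end{proof}

By Lemma~\ref{lem:profile}~(c), the profile winds rapidly around the sphere if $\gamma$ is large. The next proposition shows that this makes it unstable.

\begin{proposition}\label{prop:unstable}
For every $\alpha>0$, there is an integer $\gamma\ge1$ such that $L$ has an eigenvalue with positive real part.
\end{proposition}

\begin{proof}
Suppose that there is no such $\gamma$. We use the standard facts on trace class operators from~\cite[Chapters~2--3]{Sim05}. In particular, $\det(I-\KK)$ is holomorphic in $\KK$, vanishes if and only if $1$ is an eigenvalue of $\KK$, and is bounded by $\exp\norm\KK1$.

{\bf Step 1 (Rescaling).} Put $x=\gamma r$, $Y=rV$, and $\lambda=\gamma^2\Lambda$. This identifies $H$ with $H_0^1(0,\infty)$ and turns $\gamma^{-2}L$ into
\[
Z\partial_x^2+P_\gamma+ZA_\gamma(x/\gamma),\qquad P_\gamma:=\frac{x\partial_x-1}{2\gamma^2}-\frac{M_3J}\gamma,\qquad A_\gamma:=\frac A{\gamma^2}.
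\]
By Lemma~\ref{lem:profile}, the matrices $A_\gamma$ are uniformly Lipschitz and $|A_\gamma(r)|\le C/(1+r^2)$. Along a subsequence $\gamma\to\infty$, they converge uniformly to a symmetric matrix $A_\infty(r)$ with eigenvalues $0$ and $\kappa(r)^2$. Here, $\kappa\ge0$ is continuous, and $\kappa\not\equiv0$ by Lemma~\ref{lem:profile}~(c).

{\bf Step 2 (A normal family).} Let $G_\gamma(\Lambda):=(\Lambda-Z\partial_x^2-P_\gamma)^{-1}$. By~\eqref{eq:coercive}, it is bounded from $H^{-1}$ to $H_0^1$, uniformly in $\gamma$ and in $\Re\Lambda\ge\delta>0$. Its norm on $L^2$ is at most $1/\Re\Lambda$. Multiplication by $b(x):=A_\gamma(x/\gamma)^{1/2}$ is a Hilbert--Schmidt operator from $H_0^1$ to $L^2$, and from $L^2$ to $H^{-1}$, with squared norm $\lesssim\int|b|^2\lesssim\gamma$. Therefore,
\[
\KK_\gamma(\Lambda):=b\,G_\gamma(\Lambda)Z\,b\quad\text{satisfies}\quad\norm{\KK_\gamma(\Lambda)}1\le C_\delta\gamma\quad\text{for }\Re\Lambda\ge\delta .
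\]
If $\KK_\gamma f=f\neq0$, then $G_\gamma Zbf$ is an eigenfunction of the rescaled operator. Hence, $\det(I-\KK_\gamma(\Lambda))$ has no zeros in $\Re\Lambda>0$. For real $\Lambda\ge\Lambda_0$, with $\Lambda_0$ independent of $\gamma$, the operator norm of $\KK_\gamma$ is at most $1/2$. Consequently,
\[
f_\gamma(\Lambda):=\frac1\gamma\log\det(I-\KK_\gamma(\Lambda))=-\sum_{n\ge1}\frac{\tr\KK_\gamma(\Lambda)^n}{n\gamma}\qquad(\Lambda\ge\Lambda_0)
\]
extends holomorphically to $\Re\Lambda>0$, and the terms of the series are $O(2^{-n})$ uniformly in $\gamma$. Moreover, $\Re f_\gamma\le C_\delta$ for $\Re\Lambda\ge\delta$. By the Borel--Carath\'eodory inequality and Montel's theorem, a subsequence converges to a holomorphic function $f$ on $\Re\Lambda>0$.

{\bf Step 3 (The limit for large $\Lambda$).} Fix $\Lambda\ge\Lambda_0$ and $n\ge1$. We claim that
\begin{equation}\label{eq:trace}
\frac1\gamma\tr\KK_\gamma^n\longrightarrow\frac1{2\pi}\int_0^\infty\!\!\int_\R\tr\big[(\Lambda+Z\omega^2)^{-1}ZA_\infty(r)\big]^n\dd\omega\dd r .
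\end{equation}
If we cut off $A_\gamma$ and $A_\infty$ continuously at $r\simeq\varrho$, the Hilbert--Schmidt norm of the change in $b$ is $O(\sqrt{\gamma/\varrho})$. Both sides of~\eqref{eq:trace} thus change by $O(\varrho^{-1/2})$, uniformly in $\gamma$. We may therefore assume that $b$ is supported in $[0,\varrho\gamma]$.

The Dirichlet resolvent $G^0:=(\Lambda-Z\partial_x^2)^{-1}$ has the kernel $\mathcal G(x-x')-\mathcal G(x+x')$, where $\mathcal G$ is the inverse Fourier transform of $(\Lambda+Z\omega^2)^{-1}$. Both $\mathcal G$ and $\mathcal G'$ decay exponentially. Hence, the squared Hilbert--Schmidt norm of $P_\gamma G^0Zb$ on $L^2$ is $O(\gamma^{-2}\int|b|^2)=O(\gamma^{-1})$. By $G_\gamma-G^0=G_\gamma P_\gamma G^0$, replacing $G_\gamma$ by $G^0$ changes $\KK_\gamma$ by $O(1)$ in the trace norm.

After this replacement, the trace in~\eqref{eq:trace} is the $n$-fold integral of a cyclic product of kernels. The terms with a factor $\mathcal G(x+x')$ contribute $O(1)$. In the remaining term, we substitute $x_1=\gamma r$ and $x_i=\gamma r+z_i$ for $i\ge2$. Then, all factors $A_\gamma(x_i/\gamma)$ tend to $A_\infty(r)$. Dominated convergence and the convolution theorem prove~\eqref{eq:trace}.

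Note that $(\Lambda+Z\omega^2)^{-1}Z=(\Lambda(\alpha+J)+\omega^2)^{-1}$. Summing over $n$, we find for $\Lambda\ge\Lambda_0$ that
\begin{equation}\label{eq:flimit}
f(\Lambda)=\frac1{2\pi}\int_0^\infty\!\!\int_\R\log\frac{D(\Lambda,\omega,\kappa(r))}{D(\Lambda,\omega,0)}\dd\omega\dd r ,
\end{equation}
where $D(\Lambda,\omega,\kappa(r)):=\det\big(\Lambda(\alpha+J)+\omega^2-A_\infty(r)\big)$, i.e.,
\[
D(\Lambda,\omega,\kappa)=(1+\alpha^2)\Lambda^2+\alpha(2\omega^2-\kappa^2)\Lambda+\omega^2(\omega^2-\kappa^2).
\]

{\bf Step 4 (Contradiction).} If $|\omega|\ge\kappa$, the polynomial $D(\cdot,\omega,\kappa)$ has nonnegative coefficients and thus no root in $\Re\Lambda>0$. If $0<|\omega|<\kappa$, it has one negative and one positive root. All positive roots lie in a bounded interval $(0,\Lambda_1]$.

Let $\Phi(\Lambda)$ be the right-hand side of~\eqref{eq:flimit} with $\log|\cdot|$ in place of $\log$. Locally uniformly in $\Re\Lambda>0$, the integrand is $O((1+r^2)^{-1}(1+\omega^2)^{-1})$ outside a bounded set of $(r,\omega)$. Hence, $\Phi$ is locally integrable. By Fubini's theorem, $\Delta\Phi$ is the image of the Lebesgue measure on $\{0<|\omega|<\kappa(r)\}$ under the map to the positive root. Since $\kappa\not\equiv0$, this is a nonzero measure on $(0,\Lambda_1]$.

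Both sides of~\eqref{eq:flimit} are holomorphic near large real $\Lambda$, so that $\Phi=\Re f$ there. By unique continuation, $\Phi=\Re f$ on the connected set $\{\Re\Lambda>0\}\setminus(0,\Lambda_1]$, and hence almost everywhere. This yields $\Delta\Phi=0$, which is a contradiction.
\end{proof}

\subsection{Two approximate solutions with the same initial state}\label{sec:branches}
From now on, $\gamma$ is fixed according to Proposition~\ref{prop:unstable}.

\begin{proposition}\label{prop:branches}
There exist constants $C_1\ge1$ and $\sigma>0$ and a map $\bg_*:\R^3\to\Sp$, smooth outside the origin, with the following property. For every $N\in\mathbb N$, there are $\tau_0,c>0$ and smooth maps $\uu^\pm:(0,2\tau_0]\times\R^3\to\Sp$ with $\uu^\pm=\ee_3$ for $|x|\ge3/4$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $|\nabla\uu^\pm|^2+|\partial_t\uu^\pm|<C_1/t$ and $|\res[\uu^\pm]|<t^N$;
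\item $\uu^\pm(t)\to\bg_*$ in $W^{1,q}(B_1)$ as $t\to0$, for all $q<3$;
\item $\norm{\uu^+(t)-\uu^-(t)}{L^2(B_1)}\ge c\,t^{\sigma+3/4}$.
\end{enumerate}
If $\alpha$ is computable, then $\bg_*$ is computable in $W^{1,q}(B_1)$ for every rational $q\in[2,3)$.
\end{proposition}

\begin{proof}
{\bf Step 1 (The self-similar solution).} Let $\UU^-(t,x):=R(\gamma\log t)\MM(|x|/\sqrt t)$. Then, $\res[\UU^-]=0$. Lemma~\ref{lem:profile} yields $|\nabla\UU^-|^2+|\partial_t\UU^-|\lesssim(t+|x|^2)^{-1}$ and $|\nabla^j\UU^-|\lesssim|x|^{-j}$. By the equation, all space-time derivatives are then bounded away from $x=0$. Hence, $\UU^-$ extends smoothly to $t=0$ for $x\neq0$, with initial value $R(2\gamma\log|x|)\MM_\infty$. By dominated convergence, this value is attained in $W^{1,q}(B_1)$ for $q<3$.

Choose a smooth path $\boldsymbol P$ on $\Sp$ with $\boldsymbol P(r)=\MM_\infty$ for $r\le1/2$ and $\boldsymbol P(r)=\ee_3$ for $r\ge3/4$. Define
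\[
\bg_*(x):=R(2\gamma\log|x|)\,\boldsymbol P(|x|).
\]
If $\alpha$ is computable, Picard iteration computes $\MM$ on bounded intervals. The rate in Lemma~\ref{lem:profile}~(b) then shows that $\MM_\infty$ is computable. We can thus choose $\boldsymbol P$ and $\boldsymbol P'$ computable. Since $|\nabla\bg_*|\lesssim1/|x|$, the map $\bg_*$ is computable in $W^{1,q}(B_1)$.

{\bf Step 2 (The second branch).} By Proposition~\ref{prop:unstable} and Lemma~\ref{lem:resolvent}~(b), we can choose an eigenvalue $\lambda$ of $L$ with $\sigma:=\Re\lambda>0$ such that all eigenvalues have real part less than $2\sigma$. Its eigenfunction $\phi$ is a Schwartz function, which we take real if $\lambda$ is real. Let $V_1:=\Re(e^{\lambda s}\phi)$. If $\lambda$ is not real, the real and imaginary parts of $\phi$ are linearly independent. In both cases, $\norm{V_1(s)}{L^2}\simeq e^{\sigma s}$.

Let $\mathcal V_j$ be the space of $\R^2$-valued functions of the form $\sum_{i=0}^je^{(i\lambda+(j-i)\overline\lambda)s}\phi_i(y)$ with radial Schwartz functions $\phi_i$. For $j\ge2$, Lemma~\ref{lem:resolvent} shows that $\partial_s-L$ maps $\mathcal V_j$ onto itself. For a small tangent field $V$, put $\mmu:=(\MM+V)/|\MM+V|$. The frame components of the projection of $\res_\gamma[\mmu]$ onto the tangent plane at $\MM$ read
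\[
(\alpha+J)(\partial_s-L)V+\mathcal N(y,V,\nabla V,\nabla^2V,\partial_sV).
\]
Here, $\mathcal N$ is smooth and vanishes to second order in its last four arguments, and its derivatives grow at most polynomially in $y$. Insert $V=V_1+\dots+V_n$ with $V_j\in\mathcal V_j$, and expand $\mathcal N$ by Taylor's formula. The terms of order $j$ lie in $\mathcal V_j$ and involve only $V_1,\dots,V_{j-1}$. We choose $V_2,\dots,V_n$ successively to cancel them. Since $\res_\gamma[\mmu]$ is orthogonal to $\mmu$, it is controlled by its projection. Thus, $\res_\gamma[\mmu]=O(e^{(n+1)\sigma s})$ uniformly in $y$ as $s\to-\infty$.

Let $\UU^+$ correspond to $\mmu$ by~\eqref{eq:ansatz}, where $(n+1)\sigma\ge N+2$. Then, $\res[\UU^+]=O(t^{N+1})$. Moreover, $\mmu-\MM$ and $\partial_s\mmu$ are $O(t^\sigma)$ in every Schwartz seminorm. This has the following consequences for small $t$. The first bound in (i) holds for $\UU^\pm$ with a constant independent of $N$. On $|x|\ge1/4$, all derivatives of $\UU^+-\UU^-$ vanish to infinite order at $t=0$. Finally,
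\[
\norm{\nabla(\UU^+-\UU^-)(t)}{L^q}\lesssim t^{\sigma-\frac12+\frac3{2q}}\to0\quad\text{and}\quad\norm{(\UU^+-\UU^-)(t)}{L^2(B_{1/4})}\gtrsim t^{\sigma+3/4}.
\]

{\bf Step 3 (Localization).} On $|x|\ge1/4$, the equation $\res[\uu]=0$ with $\uu(0)=\bg_*$ determines a formal power series in $t$ with smooth coefficients. This series has unit length, since $\varphi:=|\uu|^2-1$ formally solves $\alpha\partial_t\varphi-\Delta\varphi=2|\nabla\uu|^2\varphi$. It equals $\ee_3$ for $|x|\ge3/4$, and it is the Taylor series of $\UU^\pm$ for $1/4\le|x|\le1/2$. By Borel's lemma, it is the Taylor series of a smooth map $\boldsymbol O$ with $\boldsymbol O=\ee_3$ for $|x|\ge3/4$.

Let $\zeta$ be a cut-off function with $\zeta=1$ near $\overline{B_{1/4}}$ and support in $B_{1/2}$. For small $t$, define $\uu^\pm$ as the normalization of $\zeta\,\UU^\pm+(1-\zeta)\boldsymbol O$. On $|x|\ge1/4$, these maps are smooth up to $t=0$, and their residuals vanish to infinite order there. Hence, (i)--(iii) hold for sufficiently small $\tau_0$.
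\end{proof}

\section{Proof of the main theorem}

\subsection{Localized relative energy estimate}\label{sec:stability}
The following estimate is uniform in the smoothing parameter $\delta$. In case (ii), it does not depend on the shape of the initial state outside $B_2$.

\begin{lemma}\label{lem:stability}
There is $\nu=\nu(\alpha,C_1)$ such that, for every integer $N\ge\nu$, there is $C_*=C_*(\alpha,C_1,N)$ with the following property. Let $\Gamma\ge1$ and $0<\delta\le\tau\le\min\{T,\Gamma^{-2}/2\}$, and suppose that $\overline{B_2}\subset\Omega$. Let $\uu:[0,\tau]\times\R^3\to\Sp$ be smooth with $\uu=\ee_3$ for $|x|\ge1$ and
\begin{equation}\label{eq:admissible}
|\nabla\uu|^2+|\partial_t\uu|<\frac{C_1}{t+\delta},\qquad|\res[\uu]|<(t+\delta)^N .
\end{equation}
Suppose one of the following:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\mm\in\Sol(\mm^0)$ and $\mm^0=\uu(0)$ in $\Omega$;
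\item $\mm\in\Sloc(\mm^0)$ with $\Cloc\le\Gamma$, $\norm{\nabla\mm^0}{L^2(\Omega)}^2\le\Gamma$, and $\mm^0=\uu(0)$ in $B_2$.
\end{enumerate}
Then, $\norm{\mm(t)-\uu(t)}{L^2(B_1)}\le C_*\tau^N$ for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
In case (i), let $\zeta:=1$ and $\mathfrak d:=0$. In case (ii), let $\zeta:=\zeta_0^n$ with $n:=4N+3$, where $0\le\zeta_0\le1$ is a fixed cut-off function with support in $B_2$ and $\zeta_0=1$ on $B_1$. In both cases, \eqref{eq:local} holds for $\chi=\zeta^2$. We abbreviate $\vv:=\mm-\uu$, $\res:=\res[\uu]$, and $\widetilde t:=t+\delta$, and we denote time derivatives by a dot.

{\bf Step 1.} Integration by parts and~\eqref{eq:weak2} with $\ppsi=\chi\dot\uu$ give
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\,\frac12\int_\Omega\chi|\nabla\uu|^2&=\int_\Omega\chi\big(\res\cdot\dot\uu-\alpha|\dot\uu|^2\big)-\int_\Omega\dot\uu\cdot(\nabla\chi\cdot\nabla)\uu,\\
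\frac{\mathrm d}{\mathrm dt}\int_\Omega\chi\nabla\mm:\nabla\uu&=\int_\Omega\chi\big(|\nabla\mm|^2\mm\cdot\dot\uu-(\alpha\dot\mm+\mm\times\dot\mm)\cdot\dot\uu-\dot\mm\cdot\Delta\uu\big)\\
&\qquad-\int_\Omega\big(\dot\uu\cdot(\nabla\chi\cdot\nabla)\mm+\dot\mm\cdot(\nabla\chi\cdot\nabla)\uu\big).
\end{align*}
We integrate in time, add the first identity to~\eqref{eq:local}, and subtract the second one. We replace $\Delta\uu$ by means of~\eqref{eq:res} and use
\[
\mm\cdot\dot\uu=\vv\cdot\dot\uu,\qquad\uu\cdot\dot\mm=-\vv\cdot\dot\vv-\vv\cdot\dot\uu,\qquad(\mm\times\dot\mm)\cdot\dot\uu+(\uu\times\dot\uu)\cdot\dot\mm=(\vv\times\dot\vv)\cdot\dot\uu .
\]
Since $\chi\vv(0)=0$, we obtain, for almost all $t$,
\begin{align*}
&\frac12\int_\Omega\chi|\nabla\vv(t)|^2+\int\chi\dd\mathfrak d_t+\alpha\int_{\Omega_t}\chi|\dot\vv|^2\\
&\quad\le\int_{\Omega_t}\chi\Big(|\nabla\uu|^2\,\vv\cdot\dot\vv+(\vv\times\dot\vv)\cdot\dot\uu-(2\nabla\uu:\nabla\vv+|\nabla\vv|^2)\,\vv\cdot\dot\uu-\res\cdot\dot\vv\Big)\\
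&\qquad-\int_{\Omega_t}\dot\vv\cdot(\nabla\chi\cdot\nabla)\vv+\Gamma\int_0^t\!\!\int|\nabla\zeta|^2\dd\mathfrak d_s\dd s .
\end{align*}

{\bf Step 2.} Define
\[
\mathcal E(t):=\int_\Omega\chi\Big(\frac12|\nabla\vv|^2+\frac{|\vv|^2}{\widetilde t}\Big)+\int\chi\dd\mathfrak d_t .
\]
Note that $\partial_t(|\vv|^2/\widetilde t)\le2|\vv||\dot\vv|/\widetilde t$ and $|\vv|\le2$. By~\eqref{eq:admissible} and Young's inequality, all terms with $\dot\vv$ can be absorbed. With $\widetilde s:=s+\delta$ and $\nu=\nu(\alpha,C_1)$, we get
\[
\mathcal E(t)\le\int_0^t\Big(\frac\nu{\widetilde s}\,\mathcal E(s)+C\,\widetilde s^{\,2N}+C\Gamma\int|\nabla\zeta|^2\big(|\nabla\vv|^2\dd x+\mathrm d\mathfrak d_s\big)\Big)\dd s .
\]
In case (i), the last term vanishes. In case (ii), we distinguish whether or not $\zeta_0^2\ge\widetilde s^{1/2}$ and find
\[
|\nabla\zeta|^2\le C\zeta_0^{2n-2}\le C\big(\widetilde s^{-1/2}\chi+\widetilde s^{\,2N+1}\big).
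\]
By~\eqref{eq:local} with $\zeta=1$ and by~\eqref{eq:admissible}, the total mass of $|\nabla\vv|^2\dd x+\mathrm d\mathfrak d_s$ is at most $C(\Gamma+1/\widetilde s)\le C/\widetilde s$. In both cases, this yields
\[
\mathcal E(t)\le\int_0^t\Big(\big(\nu\,\widetilde s^{-1}+C\Gamma\widetilde s^{-1/2}\big)\mathcal E(s)+C\Gamma\widetilde s^{\,2N}\Big)\dd s .
\]
Since $\Gamma\,\widetilde t^{1/2}\le1$ and $N\ge\nu$, the Gronwall lemma proves
\[
\mathcal E(t)\le C\Gamma\int_0^t(\widetilde t/\widetilde s)^\nu\,\widetilde s^{\,2N}\dd s\le C\,\widetilde t^{\,2N}.
\]
With $\widetilde t\le2\tau\le1$ and $\vv\in C([0,\tau];L^2(\Omega))$, this concludes the proof.
\end{proof}

We now fix an integer $N\ge\max\{\nu,\sigma+3\}$ and the corresponding maps $\uu^\pm$ from Proposition~\ref{prop:branches}. Let $Q_\tau:=(\tau/2,\tau)\times B_1$. After decreasing $\tau_0$, we may assume that $\tau_0\le1/2$ is rational and that, for all $0<\tau\le\tau_0$,
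\begin{equation}\label{eq:gap}
\norm{\uu^+-\uu^-}{L^2(Q_\tau)}>4\tau^{N-1}\qquad\text{and}\qquad C_*\tau^{N+1/2}\le\tau^{N-1}.
\end{equation}
In the situation of Lemma~\ref{lem:stability} with $\tau\le\tau_0$, it then holds that
\begin{equation}\label{eq:trap}
\norm{\mm-\uu}{L^2(Q_\tau)}\le\tau^{N-1}.
\end{equation}
Note that $\uu^\pm(\delta+\cdot)$ satisfies~\eqref{eq:admissible} for $0<\delta\le\tau\le\tau_0$ and tends to $\uu^\pm$ in $L^2(Q_\tau)$ as $\delta\to0$.

\subsection{Proof of Theorem~\ref{thm:main}~(a)}
By scaling, we may assume that $\overline{B_2}\subset\Omega$. Let $\bg:=\bg_*$ and $\bg_j^\pm:=\uu^\pm(\delta_j)$ with $\delta_j\to0$. Then, $\bg_j^\pm\to\bg$ in $W^{1,q}(\Omega)$. Let $\tau:=\min\{\tau_0,T\}$ and $\mm_j^\pm\in\Sol(\bg_j^\pm)$. For large $j$, we apply Lemma~\ref{lem:stability}~(i) with $\Gamma=1$ and $\uu=\uu^\pm(\delta_j+\cdot)$. By~\eqref{eq:gap}--\eqref{eq:trap}, it follows that $\norm{\mm_j^+-\mm_j^-}{L^2(Q_\tau)}\ge2\tau^{N-1}$. \qed

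\subsection{Proof of Theorem~\ref{thm:main}~(b)}\label{sec:proofb}
The numbers $\gamma$, $N$, $\tau_0$, and $C_1$, which we may take to be an integer, are finitely many rational constants. We build them into the programs below.

{\bf Step 1 (A terminating search).} Fix a computable smooth function $\beta$ which is positive in $B_1$ and vanishes outside. A \emph{candidate} is a pair $(\delta,\uu)$, where $\delta>0$ is rational and $\uu$ is the normalization of $\ee_3+\beta\,\boldsymbol\Pi$ for a polynomial $\boldsymbol\Pi(t,x)$ with rational coefficients. Given a rational $\tau\in(0,\tau_0]$, an integer $\ell\ge1$, and a rational polynomial $\ww$, we call a candidate \emph{successful} if $\delta\le\tau$, if $\ee_3+\beta\,\boldsymbol\Pi\neq0$ and~\eqref{eq:admissible} hold on $[0,\tau]\times\overline{B_1}$, and if
\begin{equation}\label{eq:success}
\norm{\uu(0)-\bg_*}{W^{1,q}(B_1)}<2^{-\ell}\qquad\text{and}\qquad\norm{\uu-\ww}{L^2(Q_\tau)}>2\tau^{N-1}.
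\end{equation}
A successful candidate always exists. Indeed, by~\eqref{eq:gap}, one of the maps $\uu^\pm$ has distance greater than $2\tau^{N-1}$ from $\ww$ in $L^2(Q_\tau)$. For this sign and a small rational $\delta$, the map $\uu^\pm(\delta+\cdot)$ satisfies~\eqref{eq:admissible} and~\eqref{eq:success}. The function $(\uu^\pm(\delta+\cdot)-\ee_3)/\beta$, extended by zero, is smooth. We approximate it in $C^2([0,\tau]\times\overline{B_1})$ by rational polynomials, which preserves the strict inequalities.

Apart from the decidable condition $\delta\le\tau$, success is expressed by finitely many strict inequalities between computable numbers. Hence, a program which examines all candidates in parallel finds a successful one in finite time.

{\bf Step 2 (The initial state).} Choose a rational point $x_*$ and a small rational $\rho_0\le1$ with $x_*+B_{3\rho_0}\subset\Omega$. For $n\ge1$, define
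\[
\rho_n:=4^{-n}\rho_0,\qquad x_n:=x_*+8\rho_n\ee_1,\qquad\tau_n:=\min\{\tau_0,\rho_n^2/2\},\qquad\varepsilon_n:=\rho_n^3\tau_n^{N-1}.
\]
The closed balls $x_n+\overline{B_{2\rho_n}}$ are disjoint and lie in $\Omega$. Let $\mathsf P_1,\mathsf P_2,\dots$ be an effective list of all programs, in which each program occurs infinitely often. We run $\mathsf P_n$ on the input $\varepsilon_n$ and define $\bg_n$ as follows.
\begin{itemize}
\item If it halts after $\ell$ steps and returns a polynomial $\ww$, we run the search of Step~1 for $\tau_n$, $\ell$, and $\ww_n(t,x):=\ww(\rho_n^2t,x_n+\rho_nx)$. With its result $(\delta_n,\uu_n)$, we put $\bg_n:=\uu_n(0)$.
\item Otherwise, we put $\bg_n:=\bg_*$.
\end{itemize}
Although we cannot decide which case occurs, the sequence $(\bg_n)$ is computable in $W^{1,q}(B_1)$. To approximate $\bg_n$ up to $2^{-j}$, we run $\mathsf P_n$ for $j$ steps. If it has halted, we can compute $\bg_n$. If it has not, then $\norm{\bg_n-\bg_*}{W^{1,q}(B_1)}<2^{-j}$ in both cases, by~\eqref{eq:success}. Define
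\[
\mm^0(x):=\begin{cases}\bg_n\big((x-x_n)/\rho_n\big)&\text{for }x\in x_n+B_{\rho_n},\\ \ee_3&\text{elsewhere.}\end{cases}
\]
The $n$-th ball contributes at most $C\rho_n^{3-q}$ to $\norm{\mm^0-\ee_3}{W^{1,q}(\Omega)}^q$. Hence, $\mm^0$ is computable in $W^{1,q}(\Omega)$. For sufficiently small $\rho_0$, it holds that $\norm{\mm^0-\ee_3}{W^{1,q}(\Omega)}<\eta$ and $\norm{\nabla\mm^0}{L^2(\Omega)}\le1$. Moreover, $\mm^0$ is smooth outside $\{x_*,x_1,x_2,\dots\}$.

{\bf Step 3 (Every program fails).} Let $T$ and $\Cloc$ be given, and let $\mathsf P$ be a program which returns a polynomial for every rational $\varepsilon>0$. Choose $n$ with $\mathsf P_n=\mathsf P$ so large that $\rho_n^2\tau_n\le T$ and $\Cloc\le1/\rho_n$. Let $\ww$ be the output for $\varepsilon_n$, and let $\mm\in\Sloc(\mm^0)$. The rescaled solution $\widehat\mm(t,x):=\mm(\rho_n^2t,x_n+\rho_nx)$ satisfies the assumptions of Lemma~\ref{lem:stability}~(ii) with $\Gamma=1/\rho_n$, $\tau=\tau_n$, and $(\delta,\uu)=(\delta_n,\uu_n)$. By~\eqref{eq:trap} and~\eqref{eq:success}, we have $\norm{\widehat\mm-\ww_n}{L^2(Q_{\tau_n})}>\tau_n^{N-1}$. Scaling back, we obtain
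\[
\dist_{L^2(\Omega_T)}\big(\ww,\Sloc(\mm^0)\big)\ge\rho_n^{5/2}\tau_n^{N-1}>\varepsilon_n .
\]
Thus, $\mathsf P$ violates~\eqref{eq:task}. This concludes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
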